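\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[round,semicolon]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Approximation of Elliptic Solution Operators under Rough Coefficients: Optimal Rank and Super-Localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider divergence-form elliptic equations in dimension $d\ge2$ whose coefficients are only bounded and measurable. Our goal is to determine how accurately $n$ functions can approximate all local solutions on a smaller subdomain. The best error bound known to us is $\exp(-cn^{1/d})$, whereas the rate for the Laplacian is $\exp(-cn^{1/(d-1)})$. We prove that the latter rate holds for every uniformly elliptic coefficient, on arbitrary domains, and for finite elements on arbitrary shape-regular meshes. For symmetric coefficients, we also find the optimal dependence on the contrast and the oversampling ratio. It follows that separated blocks of the solution operator and of the inverse stiffness matrix have $\epsilon$-rank $O(|\log\epsilon|^{d-1})$, and this order is optimal for the solution operator. We also prove the decay $\exp(-c\ell^{d/(d-1)})$ of the localization error conjectured by Hauck and Peterseim, and construct a multiscale space of optimal order from patches of width $O(H|\log H|^{(d-1)/d})$.
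\end{abstract}

\section{Introduction}

Consider the elliptic equation
\[
-\operatorname{div}(A\nabla u)=f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\]
where $\Omega\subset\R^d$ is open, $d\ge2$, and $A$ is a measurable field of real matrices with
\begin{equation}\label{eq:ell}
A(x)\xi\cdot\xi\ge\lambda|\xi|^2,\qquad |A(x)\xi|\le\Lambda|\xi|,\qquad \xi\in\R^d,
\end{equation}
for some $0<\lambda\le\Lambda$. The equation models, for example, flow in porous media and conduction in composites. In these applications $A$ varies on scales far below any affordable mesh, so no smoothness can be assumed.

Several numerical methods for this equation rest on one approximation property. A solution of the homogeneous equation on a set $D^*$ is close, on a smaller set $D$, to a fixed space of low dimension $n$. The smallest possible error is a Kolmogorov $n$-width. For the Laplacian and concentric balls, spherical harmonics show that it decays like $\exp(-cn^{1/(d-1)})$.

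One use of this property is the compression of the inverse operator by hierarchical matrices. Under \eqref{eq:ell}, \citet{BH03} approximated the Green's function on separated sets to accuracy $\epsilon$ with $O(|\log\epsilon|^{d+1})$ separable terms. \citet{FMP15} obtained the same order for inverse stiffness matrices on quasi-uniform meshes, and \citet{AFM21} treated classes of graded meshes. Another use is the spectral generalized finite element method of \citet{BL11}, whose local error was bounded by essentially $\exp(-cn^{1/(d+1)})$; see also \citet{MSD22}. \citet{Ma23} improved these results to $\exp(-cn^{1/d})$ and $O(|\log\epsilon|^d)$ for a wide class of equations. These are the best general bounds we know. They leave open whether rough coefficients really need more functions than the Laplacian does.

The same gap appears in numerical homogenization. \citet{MP14} computed multiscale basis functions on patches of $\ell$ layers of a mesh of width $H$, with a localization error of order $\exp(-c\ell)$. Optimal accuracy then requires patches of width $O(H|\log H|)$. \citet{HP23} proposed to use local right-hand sides that are almost orthogonal to all local solutions. They conjectured that the error becomes $\exp(-c\ell^{d/(d-1)})$, so that the width $O(H|\log H|^{(d-1)/d})$ would suffice. Their justification relies on an unproved decay property of Steklov eigenfunctions; see also \citet{FHKP24}. A patch contains about $\ell^d$ cells, so the exponent $1/d$ gives only $\exp(-c\ell)$.

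In this paper, we show that the exponent is $1/(d-1)$ for all coefficients satisfying \eqref{eq:ell}. We deduce the optimal rank of the inverse operator and the conjectured super-exponential decay.

Our problem has an analogue in covariance estimation. Let $K$ be a symmetric stiffness matrix, and split a Gaussian vector with covariance $\Sigma=K^{-1}$ into interior values $Y$ and exterior values $X$. The conditional mean operator $\Sigma_{YX}\Sigma_{XX}^{-1}=-K_{YY}^{-1}K_{YX}$ is the discrete harmonic extension, so our problem is the low-rank approximation of a part of this operator. For bandable covariances, \citet{LLL21} observed that the conditional mean operator depends, up to a small error, only on a block of covariates next to the interface. Their blockwise tapering estimator works on this block alone, and its error is governed by the block instead of the ambient dimension. Our argument has a similar feature on a sequence of nested interfaces. Their estimates require a bounded condition number, which $K$ does not have uniformly in the mesh, so we prove the blockwise estimate by an energy argument.

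Two ingredients come from earlier work. Iterating a Caccioppoli inequality over nested sets is common to the width bounds cited above, and the improvement of \citet{Ma23} also exploits the small volume of a layer. We combine the layers differently, by following a Gram determinant. Growth estimates for such determinants are a known tool for counting harmonic functions of polynomial growth; see \citet{Li97}, \citet{CM98} and \citet{LW00}. In particular, \citet{LW00} treat measurable symmetric coefficients on concentric balls, and in that setting our Lemma \ref{lem:det} is an estimate of the same kind as theirs. We are not aware that this tool has been applied to the problems above. The blockwise version needs no spheres, which lets us treat arbitrary sets, boundary patches, nonsymmetric coefficients and finite elements.

Section \ref{sec:width} introduces the blockwise tapering estimate and gives matching upper and lower bounds for the width. Section \ref{sec:rank} treats the inverse operator, and Section \ref{sec:super} treats super-localization. Section \ref{sec:disc} discusses what remains open. All proofs are collected in Appendix \ref{sec:proofs}.

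\section{Blockwise tapering and width analysis}\label{sec:width}

\subsection{Notation}

Let $\kappa=\Lambda/\lambda$ be the contrast. Set $\gamma=\kappa^{1/2}$ if $A$ is symmetric, and $\gamma=\kappa$ otherwise. We extend $A$ by $\lambda I$ outside $\Omega$, and extend functions on $\Omega$ by zero. For a measurable set $S$, let $|S|$ be its volume and $\|\cdot\|_S$ the $L^2(S)$ norm, and let
\[
a(u,v)=\int A\nabla u\cdot\nabla v,\qquad E_S(u)=\int_S A\nabla u\cdot\nabla u .
\]
Condition \eqref{eq:ell}, together with $|A\xi|^2\le\Lambda A\xi\cdot\xi$ for symmetric $A$, gives
\begin{equation}\label{eq:gamma}
\|A\nabla u\|_S\,\|\nabla u\|_S\le\gamma E_S(u).
\end{equation}

We treat two cases together. In the \emph{continuous case}, $V=H_0^1(\Omega)$, and no regularity of $\partial\Omega$ is assumed. In the \emph{discrete case}, $\Omega$ is a bounded polyhedron with a conforming simplicial mesh, and $V$ is the space of continuous piecewise polynomials of degree at most $p$ that vanish on $\partial\Omega$. We assume only that every simplex $T$ contains a ball of radius $\sigma\diam T$. The letters $C$ and $c$ denote positive constants depending only on $d$ and, in the discrete case, on $p$ and $\sigma$.

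For an open set $D^*\subset\R^d$, let $\cH(D^*)$ be the space of functions $u$ such that
\begin{equation}\label{eq:harm}
a(u,v)=0\quad\text{for all $v\in V$ with compact support in $D^*$.}
\end{equation}
In the discrete case $u$ ranges over $V$. In the continuous case $u$ ranges over the functions in $H^1_{\rm loc}(D^*)$ with $\nabla u\in L^2(D^*)$ and $\theta u\in V$ for all $\theta\in C_c^\infty(D^*)$. The set $D^*$ may cross $\partial\Omega$. For $D\subset D^*$, the width is
\[
d_n(D,D^*)=\inf_{\substack{W\subset\cH(D^*)\\ \dim W\le n}}\ \sup_{\substack{u\in\cH(D^*)\\E_{D^*}(u)\le1}}\ \inf_{w\in W}E_D(u-w)^{1/2}.
\]

Throughout, $D$ is a nonempty bounded open set. Let $D_0=D$, and let $D_t=\{x:\dist(x,D)<t\}$ for $t>0$. We measure the size of the interface by
\[
m(D,\delta)=\delta^{-d}\,|D_\delta\setminus D| .
\]
If $D$ is a cube of side $\rho$ and $\delta\le\rho$, then $m(D,\delta)\le C(\rho/\delta)^{d-1}$.

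\subsection{Blockwise tapering}

For $t\ge0$ and $h>0$, define the tapering function
\begin{equation}\label{eq:taper}
\chi(x)=\begin{cases}
1,&\dist(x,D)\le t+3h,\\
\{t+4h-\dist(x,D)\}/h,& t+3h<\dist(x,D)<t+4h,\\
0,&\text{otherwise}.
\end{cases}
\end{equation}
When a local solution is multiplied by $\chi$, only its values in a block around the interface produce an error. Lemma \ref{lem:shell} turns this into a contraction, at a cost that depends only on the size of the block.

\begin{lemma}\label{lem:shell}
Suppose $D_{t+7h}\subset D^*$, and let $S=D_{t+7h}\setminus D_t$. There exist a constant $c_1\in(0,1/4]$, depending only on $d,p,\sigma$, and a subspace of $\cH(D^*)$ of codimension at most $Ch^{-d}|S|$ on which
\[
E_{D_t}(u)\le e^{-c_1/\gamma}\,E_{D_{t+7h}}(u).
\]
\end{lemma}

Divide $D_\delta\setminus D$ into $L$ such blocks. On average, each needs about $mL^{d-1}$ linear conditions, where $m=m(D,\delta)$. Imposing all of them gives the factor $e^{-c_1L/\gamma}$ at codimension about $mL^d$, which corresponds to the exponent $1/d$.

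We avoid this cost by measuring volume. Each block contracts most directions of an $n$-dimensional space once $n$ is a large multiple of $mL^{d-1}$. The exceptional directions change from block to block, but a determinant does not depend on which directions they are. For a subspace $U$ with a fixed basis, let $\Delta_U(S)$ be the logarithm of the determinant of the symmetric matrix representing $E_S$ on $U$.

\begin{lemma}\label{lem:det}
Suppose $D_\delta\subset D^*$, and let $U\subset\cH(D^*)$ be an $n$-dimensional subspace on which $E_D$ is positive definite. There exists a constant $C_1$, depending only on $d,p,\sigma$, such that for every integer $L\ge0$,
\[
\Delta_U(D_\delta)-\Delta_U(D)\ge\frac{c_1}{\gamma}\big\{nL-C_1m(D,\delta)L^d\big\}.
\]
\end{lemma}
Both lemmas are proved in Appendix \ref{ssec:lemmas}.

\subsection{Upper and lower bounds for the width}

Theorem \ref{thm:upper} gives the rate of approximation in both the continuous and the discrete case. Its constant does not depend on $\Omega$, on the shape of $D$, or on the size and grading of the mesh.

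\begin{theorem}\label{thm:upper}
Suppose \eqref{eq:ell} holds and $D_\delta\subset D^*$. For every $n\ge1$, there exist $w_1,\dots,w_n\in\cH(D^*)$ and linear functionals $\psi_j$ with $|\psi_j(u)|^2\le E_{D^*}(u)$ such that $Pu=\sum_j\psi_j(u)w_j$ satisfies
\[
E_D(u-Pu)^{1/2}\le2\exp\Big[-\frac c\gamma\Big\{\frac n{m(D,\delta)}\Big\}^{1/(d-1)}\Big]\,E_{D^*}(u)^{1/2}
\]
for all $u\in\cH(D^*)$. In particular, $d_n(D,D^*)$ is at most the factor on the right.
\end{theorem}

In the plane, the decay is therefore exponential in $n$. Next, we show that the rate cannot be improved. Let $B_r\subset B_R$ be concentric open balls of radii $r<R$.

\begin{theorem}\label{thm:balls}
\begin{enumerate}
\item[(a)] If \eqref{eq:ell} holds, $R\ge2r$ and $n\ge C$, then
\[
d_n(B_r,B_R)\le(r/R)^{\,c\,n^{1/(d-1)}/\gamma}.
\]
\item[(b)] In the continuous case with $B_R\subset\Omega$, for all $0<\lambda\le\Lambda$ there exists a symmetric $A$ satisfying \eqref{eq:ell} such that, for all $n\ge1$,
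\[
d_n(B_r,B_R)\ge(r/R)^{\,(d-2)/2+C\,n^{1/(d-1)}/\sqrt\kappa}.
\]
\end{enumerate}
\end{theorem}

Thus, for $R\ge2r$ and $n\ge C\kappa^{(d-1)/2}$, the worst case over symmetric coefficients is
\[
-\log\sup_A d_n(B_r,B_R)\asymp\kappa^{-1/2}\,n^{1/(d-1)}\log(R/r),
\]
with constants depending only on $d$.

The exponent is unchanged by lower-order terms. The next theorem includes heterogeneous Helmholtz equations, for which $\mu$ is proportional to the wave number.

\begin{theorem}\label{thm:lower-order}
In the continuous case, replace $a(u,v)$ in \eqref{eq:harm} by $a(u,v)+\int(b\cdot\nabla u+qu)v$, where $b$ and $q$ are real and measurable, $|b|\le\lambda\mu$ and $|q|\le\lambda\mu^2$ for some $\mu>0$. If $D$ is a cube of side $\rho\ge\delta$, then Theorem \ref{thm:upper} holds for all $n\ge C(1+\mu\rho)^d$.
\end{theorem}
See Appendix \ref{ssec:width} for the proofs of these three theorems.

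\section{Low-rank approximation of the inverse}\label{sec:rank}

The applications need function values as well as gradients. Let $Q$ be an open cube of side $\rho$, let $0<\delta\le\rho$, and define
\[
\tn u_S^2=\|\nabla u\|_S^2+\rho^{-2}\|u\|_S^2,\qquad
\epsilon_n=\kappa^{1/2}\exp\Big(-\frac{c\,\delta}{\gamma\rho}\,n^{1/(d-1)}\Big),
\]
where $c$ is a sufficiently small constant.

\begin{lemma}\label{lem:cube}
For every $n\ge0$, there exists a linear map $P:\cH(Q_\delta)\cap H^1(Q_\delta)\to\cH(Q_\delta)$ of rank at most $n$ such that $\tn{u-Pu}_Q\le C\epsilon_n\tn u_{Q_\delta}$ for all $u$.
\end{lemma}

Suppose $\Omega$ is bounded. In the continuous case, let $\cG f\in V$ be the solution of $a(\cG f,v)=\int fv$ for all $v\in V$. In the discrete case, let $\phi_j$ be the Lagrange basis of $V$, with nodes $x_j$. Let $K=(a(\phi_j,\phi_i))_{i,j}$ be the stiffness matrix, and let $M$ be the diagonal matrix with entries $\|\phi_j\|_\Omega^2$.

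\begin{theorem}\label{thm:rank}
Suppose \eqref{eq:ell} holds and $\delta\le\rho\le\diam\Omega$. Each of the following operators lies within operator-norm distance $C\lambda^{-1}(\diam\Omega)^2\epsilon_n$ of an operator of rank at most $n$:
\begin{enumerate}
\item[(a)] the map $f\mapsto(\cG f)|_Q$ from $L^2(\Omega\setminus Q_\delta)$ to $L^2(Q)$;
\item[(b)] the block $(M^{1/2}K^{-1}M^{1/2})_{I\times J}$, where $I=\{j:\operatorname{supp}\phi_j\subset\overline Q\}$ and $J=\{j:x_j\notin Q_\delta\}$.
\end{enumerate}
\end{theorem}
The lemma and the theorem are proved in Appendix \ref{ssec:rank}.

If $\rho/\delta\le\eta$ and $0<\epsilon<1$, the rank
\[
n=\big\lceil C\{\eta\gamma\log(C\kappa/\epsilon)\}^{d-1}\big\rceil
\]
gives an error of at most $\epsilon\lambda^{-1}(\diam\Omega)^2$. In three dimensions, this replaces $|\log\epsilon|^3$ by $|\log\epsilon|^2$. On a quasi-uniform mesh, $M$ is comparable to a multiple of the identity, so (b) is a statement about the blocks of $K^{-1}$ itself.

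The exponent in (a) is optimal. To see this, let $A=I$ and $\overline{Q_\delta}\subset\Omega$, and fix $\theta\in C_c^\infty(\Omega)$ equal to one on $Q_\delta$. If $u$ is a harmonic polynomial of degree at most $k$, then $\theta u=\cG f$ for $f=-\Delta(\theta u)$, which vanishes on $Q_\delta$. Homogeneous harmonic polynomials of different degrees are orthogonal on concentric balls. Comparing a ball inside $Q$ with a ball containing $\overline\Omega$ therefore gives $\|f\|_\Omega\le C_0^{k+1}\|u\|_Q$, where $C_0$ depends only on the geometry. These polynomials form a space of dimension at least $ck^{d-1}$. Hence the $n$th singular value in (a) is at least $\exp(-C_0'n^{1/(d-1)})$ for a geometric constant $C_0'$.

\section{Super-localization}\label{sec:super}

In this section we work in the continuous case, and constants may also depend on $\lambda$ and $\Lambda$. Let $1/H$ be an integer, and consider the Cartesian mesh of width $H$.

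First, let $\Omega=(0,1)^d$. For a cell $T\subset\Omega$, the patch $\omega$ of order $\ell$ is the intersection of $\Omega$ with the open cube of side $(2\ell+1)H$ concentric with $T$. Let
\[
Y(\omega)=\{v\in H^1(\omega): v=0\text{ on }\partial\omega\cap\partial\Omega,\ a(v,w)=0\text{ for all }w\in H_0^1(\omega)\}.
\]
\citet{HP23} select a normalized piecewise constant function $g$ on $\omega$ that is as close to orthogonal to $Y(\omega)$ as possible. Their basis function is the solution $\cG_\omega g\in H_0^1(\omega)$ of the equation on $\omega$ with right-hand side $g$. Theorem \ref{thm:slod} establishes the decay that they conjectured, with a prefactor independent of $H$ and $\ell$.

\begin{theorem}\label{thm:slod}
Suppose $A$ is symmetric and satisfies \eqref{eq:ell}. For every cell $T$ and every integer $1\le\ell\le1/H$, there exists a space of piecewise constant functions on $\omega$, of dimension at least $\frac12(\ell/2)^d$, in which every $g$ satisfies
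\begin{align}
\Big|\int_\omega gv\Big|&\le C\exp(-c\ell^{d/(d-1)})\,\|g\|_\omega\|v\|_{H^1(\omega)}\quad\text{for all }v\in Y(\omega),\label{eq:slod1}\\
\|\nabla(\cG g-\cG_\omega g)\|_\Omega&\le C\exp(-c\ell^{d/(d-1)})\,\|g\|_\omega.\label{eq:slod2}
\end{align}
\end{theorem}

The error analysis of \citet{HP23} also assumes that the functions $g$ selected on different patches form a stable basis. We do not prove that assumption. Instead, we reach the predicted patch width without it, using the partition of unity construction of \citet{BL11}; see \citet{FHKP24} for a related combination.

Let $\Omega$ now be any open subset of $(0,1)^d$, and let $r=\ell H\le1$. For $z\in r\mathbb Z^d$, put $Q^z=z+(-r,r)^d$ and $\omega_z=\Omega\cap\{z+(-2r,2r)^d\}$. Let $\theta_z$ be the multilinear hat function supported in $\overline{Q^z}$. Let $X_z$ be the space of the local solutions $\cG_{\omega_z}g$ with $g$ constant on the mesh cells. Let $W_z$ be the range of the map in Lemma \ref{lem:cube} for $Q=Q^z$, $\delta=r$ and $n=\ell^d$. Both spaces are determined by $A|_{\omega_z}$. Define
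\[
V_{H,\ell}=\sum_{z:\,Q^z\cap\Omega\ne\emptyset}\theta_z(X_z+W_z)\subset H_0^1(\Omega).
\]

\begin{theorem}\label{thm:method}
Suppose \eqref{eq:ell} holds. Then $\dim V_{H,\ell}\le CH^{-d}$, and for every $f\in L^2(\Omega)$ the Galerkin solution $u_{H,\ell}\in V_{H,\ell}$ satisfies
\[
\|\nabla(\cG f-u_{H,\ell})\|_\Omega\le C\Big\{H+\frac1{\ell H}\exp(-c\ell^{d/(d-1)})\Big\}\|f\|_\Omega.
\]
\end{theorem}
See Appendix \ref{ssec:super} for the proofs of both theorems.

For small $H$, set $\ell=\lceil(2c^{-1}|\log H|)^{(d-1)/d}\rceil$. The error is then $O(H)\|f\|_\Omega$ with $O(H^{-d})$ unknowns. Each basis function is supported in, and computed from, a patch of width $O(H|\log H|^{(d-1)/d})$.

\section{Discussion}\label{sec:disc}

We have shown that local solutions of an elliptic equation with measurable coefficients can be approximated with the same exponent as harmonic functions. The exponent reflects the dimension of the interface. Tapering on one block costs a number of conditions proportional to the size of that block, and the determinant allows this cost to be paid once for all blocks. This gives the optimal order of the rank of the inverse operator and the super-exponential decay of the localization error.

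Some questions remain. The stability of the basis of \citet{HP23}, which has exactly one function per cell, is not addressed here; our space $V_{H,\ell}$ is larger by a constant factor. We have not shown that the patch width in Theorem \ref{thm:method} is necessary, or that $\gamma=\kappa$ is sharp for nonsymmetric coefficients. We have also not tracked the dependence on the polynomial degree $p$.

\appendix
\section{Proofs of main theorems}\label{sec:proofs}

We use the Poincar\'e inequality of \citet{PW60} and \citet{Be03}: if $F$ is bounded, open and convex, and $u\in H^1(F)$ has mean zero, then $\|u\|_F\le\pi^{-1}(\diam F)\|\nabla u\|_F$.

\subsection{Proofs of Lemmas \ref{lem:shell} and \ref{lem:det}}\label{ssec:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:shell}]
Write $\varrho(x)=\dist(x,D)$, and let
\[
R_0=\{t+3h\le\varrho\le t+4h\},\qquad R_1=\{t+2h\le\varrho\le t+5h\}.
\]
Take a grid of closed cubes of diameter $h$. The cubes that meet $R_1$ lie in $\{t+h\le\varrho\le t+6h\}\subset S$, so there are at most $Ch^{-d}|S|$ of them. We require $u$ to have mean zero on each of these cubes. The Poincar\'e inequality then gives
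\begin{equation}\label{eq:poinc}
\|u\|_{R_1}\le h\|\nabla u\|_S .
\end{equation}
We claim that, after further conditions in the discrete case,
\begin{equation}\label{eq:hole}
E_{D_t}(u)\le C_2\gamma E_S(u)
\end{equation}
for a constant $C_2\ge2$.

First, consider the continuous case. The taper \eqref{eq:taper} is Lipschitz with compact support in $D^*$, so $\chi u$ is a test function in \eqref{eq:harm}. Since $|\nabla\chi|\le h^{-1}$ and $\nabla\chi=0$ outside $R_0$, we obtain from \eqref{eq:poinc} and \eqref{eq:gamma} that
\begin{equation}\label{eq:cacc}
E_{D_t}(u)\le\int\chi A\nabla u\cdot\nabla u=-\int u\,A\nabla u\cdot\nabla\chi\le\|A\nabla u\|_S\|\nabla u\|_S\le\gamma E_S(u).
\end{equation}

Next, consider the discrete case. A closed simplex that does not meet $R_0$ is either \emph{inner}, with $\varrho<t+3h$ on it, or \emph{outer}, with $\varrho>t+4h$ on it. Call a simplex that meets $R_0$ \emph{small} if its diameter is at most $h$, and \emph{large} otherwise. Small simplices lie in $R_1$.

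Let $T$ be large and $y\in T\cap R_0$. The set $y+(h/\diam T)(T-y)$ lies in $T\cap R_1$ and contains a ball of radius $\sigma h$. These balls have disjoint interiors, so there are at most $Ch^{-d}|S|$ large simplices. We require $u=0$ on all of them, which adds at most $Ch^{-d}|S|$ linear conditions.

Let $v\in V$ be the nodal interpolant of $\chi u$. Then $v=u$ on inner simplices, and $v=0$ on outer and large simplices. Thus $v$ is supported in $\{\varrho\le t+5h\}$, and $a(u,v)=0$. On a small simplex $T$, fix $y_T\in T$. The polynomial $v-\chi(y_T)u$ has nodal values bounded by $h^{-1}(\diam T)\max_T|u|$. Scaling and the equivalence of norms on polynomials give
\[
\|\nabla\{v-\chi(y_T)u\}\|_T\le Ch^{-1}\|u\|_T .
\]
Since $\chi(y_T)E_T(u)\ge0$, it follows that
\[
0=a(u,v)\ge\sum_{T\text{ inner}}E_T(u)-Ch^{-1}\|A\nabla u\|_{R_1}\|u\|_{R_1}.
\]
Only inner and large simplices meet $D_t$, and $u=0$ on the large ones. Hence the sum is at least $E_{D_t}(u)$, and \eqref{eq:hole} follows from \eqref{eq:poinc} and \eqref{eq:gamma}.

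Finally, we use the hole-filling step of \citet{Wi71}. Substituting $E_S=E_{D_{t+7h}}-E_{D_t}$ in \eqref{eq:hole} gives
\[
E_{D_t}(u)\le\Big(1-\frac1{1+C_2\gamma}\Big)E_{D_{t+7h}}(u)\le\exp\Big(-\frac1{2C_2\gamma}\Big)E_{D_{t+7h}}(u).
\]
The lemma holds with $c_1=1/(2C_2)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:det}]
The case $L=0$ follows from $E_D\le E_{D_\delta}$. For $L\ge1$, let $h=\delta/(7L)$ and $t_i=7hi$. Let $N_i$ be the codimension in Lemma \ref{lem:shell} for $t=t_i$, where $0\le i<L$. The corresponding blocks partition $D_\delta\setminus D$, so
\[
\sum_{i=0}^{L-1}N_i\le Ch^{-d}|D_\delta\setminus D|=C_1m(D,\delta)L^d .
\]
All the forms $E_{D_{t_i}}$ are positive definite on $U$. The $n$ eigenvalues of $E_{D_{t_i}}$ relative to $E_{D_{t_{i+1}}}$ on $U$ lie in $(0,1]$. By Lemma \ref{lem:shell}, the Rayleigh quotient is at most $e^{-c_1/\gamma}$ on a subspace of $U$ of dimension at least $n-N_i$. By the Courant--Fischer theorem, at least $n-N_i$ of the eigenvalues are at most $e^{-c_1/\gamma}$. Their product over all $n$ indices is the ratio of the two determinants, so
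\[
\Delta_U(D_{t_{i+1}})-\Delta_U(D_{t_i})\ge\frac{c_1}\gamma(n-N_i).
\]
Summing over $i$ proves the lemma.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:upper}--\ref{thm:lower-order}}\label{ssec:width}

We begin with a lemma that converts determinant growth into approximation.

\begin{lemma}\label{lem:convert}
Let $\beta\ge0$. Suppose $\Delta_U(D^*)-\Delta_U(D)\ge2(n+1)\beta$ for every $(n+1)$-dimensional subspace $U\subset\cH(D^*)$ on which $E_D$ is positive definite. Then, for every $\epsilon>e^{-\beta}$, there exists a map $P$ of the form in Theorem \ref{thm:upper} with $E_D(u-Pu)\le\epsilon^2E_{D^*}(u)$ for all $u\in\cH(D^*)$.
\end{lemma}

\begin{proof}
Let $X$ be the Hilbert space obtained from $\cH(D^*)$ with the seminorm $E_{D^*}^{1/2}$ by taking the quotient by its null space and completing. On $X$ we have $E_D(u)=\langle Bu,u\rangle$ for a self-adjoint operator $0\le B\le I$. Fix $s\in(e^{-\beta},\epsilon)$, and let $X_1$ be the spectral subspace of $B$ for $(s^2,1]$.

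Suppose $\dim X_1\ge n+1$. Then $E_D>s^2$ on the unit sphere of some $(n+1)$-dimensional subspace of $X$. This sphere is compact, so a small perturbation of a basis gives an $(n+1)$-dimensional $U\subset\cH(D^*)$ with $E_D>s^2E_{D^*}$ on $U\setminus\{0\}$. Hence
\[
\Delta_U(D^*)-\Delta_U(D)<-2(n+1)\log s<2(n+1)\beta,
\]
which is a contradiction.

Thus $X_1$ has an orthonormal basis $(e_j)$ with at most $n$ elements. With $\psi_j(u)=\langle u,e_j\rangle$, we have $E_D(u-\sum_j\psi_j(u)e_j)\le s^2E_{D^*}(u)$. Choose $w_j\in\cH(D^*)$ with $\sum_j\|w_j-e_j\|_X\le\epsilon-s$, and apply the triangle inequality. If $\dim X_1<n$, the remaining terms of $P$ are zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let
\begin{equation}\label{eq:L}
x=\Big\{\frac{n+1}{2C_1m(D,\delta)}\Big\}^{1/(d-1)},\qquad L=\lfloor x\rfloor .
\end{equation}
Then $C_1m(D,\delta)L^d\le(n+1)L/2$. For every $U$ as in Lemma \ref{lem:convert}, Lemma \ref{lem:det} gives
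\begin{equation}\label{eq:growth}
\Delta_U(D_\delta)-\Delta_U(D)\ge\frac{c_1(n+1)L}{2\gamma}.
\end{equation}
Since $\Delta_U(D^*)\ge\Delta_U(D_\delta)$, Lemma \ref{lem:convert} applies with $\beta=c_1L/(4\gamma)$. From $L>x-1$ and $c_1/(4\gamma)\le1/16$, we get $e^{-\beta}<2\exp\{-c_1x/(4\gamma)\}$. We take the last quantity as $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:balls}]
For (a), let $k=\lfloor\log_2(R/r)\rfloor$, so that $k\ge\frac12\log_2(R/r)$. Apply \eqref{eq:growth} with $D=B_{2^jr}$ and $\delta=2^jr$ for $0\le j<k$. For all $j$ we have $m(D,\delta)=|B_2\setminus B_1|$, so the integer $L$ in \eqref{eq:L} does not depend on $j$. It satisfies $L\ge cn^{1/(d-1)}$ when $n\ge C$. Adding the $k$ inequalities shows that Lemma \ref{lem:convert} applies to $B_r\subset B_R$ with $\beta=c_1kL/(4\gamma)$. Hence $d_n(B_r,B_R)\le e^{-\beta}$, which proves (a).

For (b), center the balls at the origin and let
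\[
A(x)=\lambda\{I+(\kappa-1)xx^T/|x|^2\}.
\]
Let $Y$ be a spherical harmonic of degree $k\ge1$, and let $\alpha_k>0$ solve
\[
\kappa\alpha_k(\alpha_k+d-2)=k(k+d-2).
\]
Then $\alpha_k\le k\{(d-1)/\kappa\}^{1/2}$. Separation of variables shows that $u=|x|^{\alpha_k}Y(x/|x|)$ solves the equation away from the origin. It belongs to $H^1(B_R)$, and $\int_{\partial B_t}|A\nabla u|=O(t^{\alpha_k+d-2})\to0$ as $t\to0$. Therefore $u\in\cH(B_R)$.

For an orthogonal family of spherical harmonics, these solutions are orthogonal in $E_{B_t}$ for every $t$. Moreover, $E_{B_t}(u)$ is proportional to $t^{2\alpha_k+d-2}$. Choose $k_0\le Cn^{1/(d-1)}$ so that the solutions of degrees $1,\dots,k_0$ span a space $U$ of dimension at least $n+1$. Given $W$ with $\dim W\le n$, some nonzero $u\in U$ is $E_{B_r}$-orthogonal to $W$. For this $u$,
\[
\inf_{w\in W}E_{B_r}(u-w)=E_{B_r}(u)\ge(r/R)^{2\alpha_{k_0}+d-2}E_{B_R}(u),
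\]
which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower-order}]
We modify the proof of Lemma \ref{lem:shell}. The set $F=D_{t+4h}$ is convex and contains $\{\chi>0\}$. Intersect it with the open cubes of a grid of diameter $1/(4\mu)$. For $t+7h\le\delta\le\rho$, this gives at most $N_*=C(1+\mu\rho)^d$ nonempty convex pieces. We additionally require $u$ to have mean zero on each piece. Then $\|u\|_F\le(4\mu)^{-1}\|\nabla u\|_F$, and
\[
\Big|\int(b\cdot\nabla u+qu)\chi u\Big|\le\Big(\frac14+\frac1{16}\Big)\lambda\|\nabla u\|_F^2\le\frac5{16}\{E_{D_t}(u)+E_S(u)\}.
\]
Adding this term to the right side of \eqref{eq:cacc} and rearranging gives $E_{D_t}(u)\le2\gamma E_S(u)$, which implies \eqref{eq:hole}.

Thus Lemma \ref{lem:shell} holds with the codimension increased by $N_*$, and Lemma \ref{lem:det} holds with $(n-N_*)L$ in place of $nL$. For $n\ge4N_*$, we obtain \eqref{eq:growth} with its right side halved. The remainder of the proof of Theorem \ref{thm:upper} is unchanged.
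\end{proof}

\subsection{Proof of Theorem \ref{thm:rank}}\label{ssec:rank}

\begin{proof}[Proof of Lemma \ref{lem:cube}]
For $n\le1$, take $P=0$. For $n\ge2$, let $P_0$ be the map of rank at most $n-1$ from Theorem \ref{thm:upper}, with $D=Q$ and $D^*=Q_\delta$. Since $m(Q,\delta)\le C(\rho/\delta)^{d-1}$, condition \eqref{eq:ell} gives
\begin{equation}\label{eq:P0}
\|\nabla(u-P_0u)\|_Q\le2\epsilon_n\|\nabla u\|_{Q_\delta}.
\end{equation}
Let $\psi(u)$ be the mean of $u-P_0u$ over $Q$. By the form of $P_0$, the functional $\psi$ has a finite norm $\|\psi\|$ with respect to $\tn\cdot_{Q_\delta}$.

If $\psi=0$, set $u_0=0$. Otherwise choose $u_0\in\cH(Q_\delta)\cap H^1(Q_\delta)$ with $\psi(u_0)=1$ and $\tn{u_0}_{Q_\delta}\le2/\|\psi\|$. Define
\[
Pu=P_0u+\psi(u)(u_0-P_0u_0),\qquad u'=u-\psi(u)u_0 .
\]
Then $P$ has rank at most $n$, and $u-Pu=u'-P_0u'$ has mean zero on $Q$. Also, $\tn{u'}_{Q_\delta}\le3\tn u_{Q_\delta}$. The Poincar\'e inequality on $Q$ and \eqref{eq:P0}, applied to $u'$, complete the proof.
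\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Let $R=\diam\Omega$, so that $\|v\|_\Omega\le R\|\nabla v\|_\Omega$ for $v\in V$. Since $\rho\le R$, Lemma \ref{lem:cube} gives
\begin{equation}\label{eq:L2}
\|u-Pu\|_Q\le CR\epsilon_n\|\nabla u\|_\Omega\quad\text{for all $u\in V$ satisfying \eqref{eq:harm} on $Q_\delta$.}
\end{equation}
If $f$ vanishes on $Q_\delta$, then $u=\cG f$ is such a function, and $\|\nabla u\|_\Omega\le\lambda^{-1}R\|f\|_\Omega$. This proves (a), with the approximation $f\mapsto(P\cG f)|_Q$.

For (b), the equivalence of norms on a reference simplex gives
\[
\sum_j\|\phi_j\|_T^2\,v(x_j)^2\le C\|v\|_T^2
\]
for all $v\in V$ and all simplices $T$. Summing over simplices, we get
\begin{equation}\label{eq:mass}
\sum_jM_{jj}v(x_j)^2\le C\|v\|_\Omega^2,\qquad\sum_{j\in I}M_{jj}v(x_j)^2\le C\|v\|_Q^2.
\end{equation}
Extend $y\in\R^J$ by zero, and let $u\in V$ have the nodal vector $K^{-1}M^{1/2}y$. Then
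\[
a(u,v)=\sum_{i\in J}M_{ii}^{1/2}y_iv(x_i),\qquad v\in V.
\]
The right side vanishes when $v$ is supported in $Q_\delta$, so $u\in\cH(Q_\delta)$. Taking $v=u$ and using \eqref{eq:mass} gives $\|\nabla u\|_\Omega\le C\lambda^{-1}R|y|$. The block in (b) maps $y$ to $(M_{jj}^{1/2}u(x_j))_{j\in I}$. We approximate it by the map $y\mapsto(M_{jj}^{1/2}(Pu)(x_j))_{j\in I}$, whose rank is at most $n$. Since $u-Pu\in V$, the error bound follows from \eqref{eq:mass} and \eqref{eq:L2}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:slod} and \ref{thm:method}}\label{ssec:super}

In this subsection, constants may depend on $\lambda$ and $\Lambda$.

\begin{proof}[Proof of Theorem \ref{thm:slod}]
Let $Q$ be the open cube concentric with $T$ of side $\rho=(2\lfloor\ell/2\rfloor+1)H$, and let $\delta=\ell H/2$. Then $\rho\le2$, $1/4\le\delta/\rho\le1/2$, and $Q_\delta$ lies in the cube defining $\omega$. After extension by zero outside $\Omega$, every $v\in Y(\omega)$ belongs to $\cH(Q_\delta)\cap H^1(Q_\delta)$.

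The set $Q\cap\Omega$ contains $N\ge(\lfloor\ell/2\rfloor+1)^d\ge(\ell/2)^d$ cells. Let $P$ be the map of Lemma \ref{lem:cube} with $n=\lfloor N/2\rfloor$, so that $\epsilon_n\le C\exp(-c\ell^{d/(d-1)})$. Consider the piecewise constant functions $g$ supported on these $N$ cells that are $L^2(Q)$-orthogonal to the range of $P$. They form a space of dimension at least $N/2$. For such $g$ and $v\in Y(\omega)$,
\[
\Big|\int_\omega gv\Big|=\Big|\int_Qg(v-Pv)\Big|\le\rho\|g\|_\omega\tn{v-Pv}_Q\le C\epsilon_n\|g\|_\omega\big(\rho\|\nabla v\|_\omega+\|v\|_\omega\big).
\]
This proves \eqref{eq:slod1}.

Next, let $w=\cG g-\cG_\omega g\in H_0^1(\Omega)$. Write $w|_\omega=w_0+v$, where $w_0$ is the $a$-orthogonal projection of $w|_\omega$ onto $H_0^1(\omega)$. Then $v\in Y(\omega)$. The energy of $w_0$ is at most that of $w$, so the Friedrichs inequality on $\Omega$ gives $\|v\|_{H^1(\omega)}\le C\|\nabla w\|_\Omega$. By symmetry, $a(\cG_\omega g,v)=0$, and hence
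\[
\lambda\|\nabla w\|_\Omega^2\le a(w,w)=\int_\omega gw-a(\cG_\omega g,w_0)=\int_\omega g(w-w_0)=\int_\omega gv.
\]
Now \eqref{eq:slod2} follows from \eqref{eq:slod1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:method}]
At most $(3/r)^d$ points $z$ occur, and $\dim X_z+\dim W_z\le(4^d+1)\ell^d$. Since $r=\ell H$, we have $\dim V_{H,\ell}\le CH^{-d}$.

Let $\Pi$ be the $L^2(\R^d)$ projection onto functions that are constant on mesh cells, and let $\tilde u=\cG\Pi f$. For $v\in V$, the Poincar\'e inequality on the cells gives
\[
\Big|\int(f-\Pi f)v\Big|=\Big|\int f(v-\Pi v)\Big|\le CH\|f\|_\Omega\|\nabla v\|_\Omega .
\]
Therefore
\begin{equation}\label{eq:data}
\|\nabla(\cG f-\tilde u)\|_\Omega\le CH\|f\|_\Omega,\qquad\|\tilde u\|_{H^1(\Omega)}\le C\|f\|_\Omega.
\end{equation}

Let $u_z=\cG_{\omega_z}\Pi f\in X_z$ and $w_z=\tilde u-u_z$. A function in $V$ with compact support in the $r$-neighborhood $Q^z_r$ of $Q^z$ belongs to $H_0^1(\omega_z)$. Hence $w_z\in\cH(Q^z_r)$. From $a(u_z,u_z)=a(\tilde u,u_z)$ we get $\|\nabla u_z\|_{\omega_z}\le\kappa\|\nabla\tilde u\|_{\omega_z}$, and the Friedrichs inequality gives $\|u_z\|_{\omega_z}\le4r\|\nabla u_z\|_{\omega_z}$. Since $r\le1$, it follows that
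\[
\tn{w_z}_{Q_r^z}\le Cr^{-1}\|\tilde u\|_{H^1(\omega_z)}.
\]

Let $P_z$ be the map defining $W_z$, and put $v=\sum_z\theta_z(u_z+P_zw_z)\in V_{H,\ell}$. The functions $\theta_z$ sum to one on $\Omega$, so $\tilde u-v=\sum_z\theta_z(w_z-P_zw_z)$. We have $|\nabla\theta_z|\le C/r$, and each point lies in at most $4^d$ of the sets $\omega_z$. Lemma \ref{lem:cube} with $n=\ell^d$ and $\delta/\rho=1/2$ then gives
\[
\|\nabla(\tilde u-v)\|_\Omega^2\le C\sum_z\tn{w_z-P_zw_z}_{Q^z}^2\le Cr^{-2}\exp(-2c\ell^{d/(d-1)})\|\tilde u\|_{H^1(\Omega)}^2 .
\]
The theorem follows from this bound, \eqref{eq:data} and C\'ea's lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Angleitner et al.(2021)]{AFM21}
Angleitner, N., Faustmann, M. and Melenk, J. M. (2021). Approximating inverse FEM matrices on non-uniform meshes with $\mathcal H$-matrices. \emph{Calcolo} 58.

\bibitem[Babu\v{s}ka and Lipton(2011)]{BL11}
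Babu\v{s}ka, I. and Lipton, R. (2011). Optimal local approximation spaces for generalized finite element methods with application to multiscale problems. \emph{Multiscale Model. Simul.} 9, 373--406.

\bibitem[Bebendorf(2003)]{Be03}
Bebendorf, M. (2003). A note on the Poincar\'e inequality for convex domains. \emph{Z. Anal. Anwend.} 22, 751--756.

\bibitem[Bebendorf and Hackbusch(2003)]{BH03}
Bebendorf, M. and Hackbusch, W. (2003). Existence of $\mathcal H$-matrix approximants to the inverse FE-matrix of elliptic operators with $L^\infty$-coefficients. \emph{Numer. Math.} 95, 1--28.

\bibitem[Colding and Minicozzi(1998)]{CM98}
Colding, T. H. and Minicozzi, W. P., II (1998). Weyl type bounds for harmonic functions. \emph{Invent. Math.} 131, 257--298.

\bibitem[Faustmann et al.(2015)]{FMP15}
Faustmann, M., Melenk, J. M. and Praetorius, D. (2015). $\mathcal H$-matrix approximability of the inverses of FEM matrices. \emph{Numer. Math.} 131, 615--642.

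\bibitem[Freese et al.(2024)]{FHKP24}
Freese, P., Hauck, M., Keil, T. and Peterseim, D. (2024). A super-localized generalized finite element method. \emph{Numer. Math.} 156, 205--235.

\bibitem[Hauck and Peterseim(2023)]{HP23}
Hauck, M. and Peterseim, D. (2023). Super-localization of elliptic multiscale problems. \emph{Math. Comp.} 92, 981--1003.

\bibitem[Lee et al.(2021)]{LLL21}
Lee, K., Lee, K. and Lee, J. (2021). Estimation of conditional mean operator under the bandable covariance structure. arXiv:2103.06420.

\bibitem[Li(1997)]{Li97}
Li, P. (1997). Harmonic sections of polynomial growth. \emph{Math. Res. Lett.} 4, 35--44.

\bibitem[Li and Wang(2000)]{LW00}
Li, P. and Wang, J. (2000). Counting dimensions of $L$-harmonic functions. \emph{Ann. of Math.} 152, 645--658.

\bibitem[Ma(2023)]{Ma23}
Ma, C. (2023). A unified framework for multiscale spectral generalized FEMs and low-rank approximations to multiscale PDEs. arXiv:2311.08761.

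\bibitem[Ma et al.(2022)]{MSD22}
Ma, C., Scheichl, R. and Dodwell, T. (2022). Novel design and analysis of generalized finite element methods based on locally optimal spectral approximations. \emph{SIAM J. Numer. Anal.} 60, 244--273.

\bibitem[M{\aa}lqvist and Peterseim(2014)]{MP14}
M{\aa}lqvist, A. and Peterseim, D. (2014). Localization of elliptic multiscale problems. \emph{Math. Comp.} 83, 2583--2603.

\bibitem[Payne and Weinberger(1960)]{PW60}
Payne, L. E. and Weinberger, H. F. (1960). An optimal Poincar\'e inequality for convex domains. \emph{Arch. Rational Mech. Anal.} 5, 286--292.

\bibitem[Widman(1971)]{Wi71}
Widman, K.-O. (1971). H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.} 5, 299--308.

\end{thebibliography}

\end{document}
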